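\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\En}{\mathcal{E}_n}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\begin{document}
\sloppy
\title[Remez inequality and quasianalyticity]{Remez inequality and quasianalyticity for sums of exponentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Remez inequality of sharp order for sums of $n$ exponentials with arbitrary complex exponents. We also show that Beurling's criterion of quasianalyticity remains true when polynomials of degree $n$ are replaced by such sums. In particular, if a nonzero absolutely convergent Fourier series vanishes on a set of positive measure, then the decreasing rearrangement of its coefficients has a finite logarithmic sum.
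\end{abstract}

\maketitle

\section{Introduction and main results}

Estimates of exponential sums which depend on the number of terms, and not on the size of the frequencies, go back to P.~Tur\'an \cite{tu}. They are a standard source of uniqueness theorems in harmonic analysis. Put
$$
\En=\bigg\{f:\ f(x)=\sum_{k=1}^n c_ke^{\lambda_kx},\quad c_k,\lambda_k\in\CC\bigg\}.
$$
F.~Nazarov \cite{n1} proved that for any $f\in\En$, any interval $I$ and any set $E\subset I$ of positive Lebesgue measure $|E|$,
\begin{equation}
\label{tn}
\sup_I|f|\le e^{|I|\max_k|{\rm Re}\,\lambda_k|}\bigg(\frac{C|I|}{|E|}\bigg)^{n-1}\sup_E|f|
\end{equation}
(see \cite{fr} for a recent proof). For small sets $E$ this is the same rate as in the Remez inequality for polynomials.

For sets of almost full measure \eqref{tn} is far from the polynomial rate. Its constant is at least $C^{n-1}$, whereas a polynomial of degree $n$ which is bounded by $1$ on $[-1,1]$ outside a set of measure $s\le 1/2$ does not exceed $e^{Cns}$ at the origin. P.~Borwein and T.~Erd\'elyi \cite{be1} obtained the bound $e^{Cns}$ for sums with {\it real} exponents. The methods available in that case rest on Descartes systems and do not extend to complex exponents (see the discussion in \cite[Section 1]{er}). Nazarov \cite{n2} proved an integral inequality with the constant $e^{Cns}$ for {\it integer} frequencies, when the set fills almost the whole period. For general exponents on an interval, even purely imaginary ones, the question whether the rate $e^{Cns}$ persists has, to our knowledge, remained open.

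In this paper we answer this question. We also solve the corresponding uniqueness problem: we determine how fast a function vanishing on a set of positive measure can be approximated by the elements of $\En$.

Throughout, $C$ and $c$ denote positive absolute constants which may change from line to line.

\subsection{Sets of almost full measure}
Our first result has no restrictions on the exponents.

\begin{theorem}
\label{remez}
Let $0<s\le 1/2$ and let $E\subset[-1,1]$ be a measurable set with $|E|\ge 2-s$. Then
\begin{equation}
\label{rem}
|f(0)|^2\le Cn\,e^{Cns}\int_E|f(x)|^2dx,\qquad f\in\En.
\end{equation}
\end{theorem}

Both $n$ and $e^{Cns}$ are of the right order (see Section \ref{exx}). Following \cite{be1}, consider the extremal quantity
$$
R_n(s)=\sup\big\{|f(0)|:\ f\in\En,\ \ |\{x\in[-1,1]:|f(x)|>1\}|\le s\big\}.
$$
For real exponents its logarithm is comparable to $ns$. For complex exponents one more term appears.

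\begin{corollary}
\label{order}
If $n$ is sufficiently large and $e^{-\sqrt n}\le s\le 1/2$, then
$$
c(ns+\log n)\le\log R_n(s)\le C(ns+\log n).
$$
\end{corollary}

\subsection{Quasianalytic classes}
Let $I$ be a compact interval. For $f\in L^2(I)$ put
$$
d_n(f)=\inf_{g\in\En}\|f-g\|_{L^2(I)}.
$$
Note that the exponents of $g$ may depend on both $f$ and $n$.

\begin{definition}
Given a nonincreasing sequence $\delta=\{\delta_n\}$ of positive numbers, denote by $\mathcal{Q}(\delta)$ the class of all $f\in L^2(I)$ with $d_n(f)=O(\delta_n)$. This class is called quasianalytic if none of its nonzero elements vanishes on a set of positive measure.
\end{definition}

For approximation by polynomials of degree $n$, a well-known theorem of A.~Beurling says that quasianalyticity is equivalent to the divergence of $\sum_n n^{-2}\log\delta_n$ (see \cite[pp.~396--403]{beu} and \cite[Section 6.1]{bns}). Its proof uses the bound on the growth of the approximants in the complex plane, and there is no such bound in $\En$. Uniqueness theorems for series with arbitrary frequencies and rapidly decreasing tails were first obtained by Tur\'an \cite{tu}. For purely imaginary exponents, \eqref{tn} gives quasianalyticity when $\liminf_n\delta_n^{1/n}=0$. We show that the free choice of the exponents does not change Beurling's condition.

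\begin{theorem}
\label{quasi}
The class $\mathcal{Q}(\delta)$ is quasianalytic if and only if
\begin{equation}
\label{div}
\sum_{n=1}^\infty\frac{\log\delta_n}{n^2}=-\infty.
\end{equation}
\end{theorem}

Polynomials of degree less than $n$ are limits of elements of $\En$, so Theorem \ref{quasi} contains Beurling's uniqueness theorem. The same series appears in R.~Sibilev's theorem on sums of Cauchy kernels with arbitrary poles in a disc \cite{si}.

In the classical theorems of Levinson--Cartwright and Beurling type (see \cite[Chapter VII]{ko}) the size of a Fourier coefficient is compared with its frequency. By Theorem \ref{quasi}, it suffices to compare it with its position in the decreasing order.

\begin{corollary}
\label{rearr}
Let $f$ vanish on a subset of $\RR$ of positive measure. Then $f\equiv0$ in each of the following cases\textup:
\begin{enumerate}
\item[(i)] $f(x)=\sum_{k\ge1}a_ke^{i\lambda_kx}$, where $\lambda_k$ are arbitrary real numbers, $\sum_k|a_k|<\infty$, and $\sum_n n^{-2}\log\sum_{k>n}|a_k|=-\infty$\textup;
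\smallskip
\item[(ii)] $f(x)=\sum_{k\in\mathbb{Z}}a_ke^{ikx}$, where $\sum_k|a_k|<\infty$, and the nonincreasing rearrangement $\{a_n^*\}_{n\ge1}$ of $\{|a_k|\}$ satisfies $\sum_n n^{-2}\log a_n^*=-\infty$.
\end{enumerate}
\end{corollary}

\subsection{Spreading theorem}
Both theorems follow from one estimate. It says that an exponential sum cannot pass from small values to large ones without taking intermediate values on a set of substantial measure. For a nonzero $f\in\En$ we write
$$
u(x)=\log|f(x)|,\qquad U(x,r)=\max_{|y-x|\le r}u(y),
$$
and we fix the number $K=256$.

\begin{theorem}
\label{spread}
Let $f\in\En\setminus\{0\}$ satisfy $u\le M$ on a compact interval $I$. Let $r>0$, $t_0<t_1<M$ and $t_2=(t_1+M)/2$. Assume that $X$ is a measurable set such that, for any $x\in X$,
$$
[x-Kr,x+Kr]\subset I,\qquad u(x)\le t_0,\qquad U(x,r)\ge\frac{9t_1+M}{10}.
$$
Then
\begin{equation}
\label{spr}
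(t_1-t_0)\,|X|\le Cn\int_I e^{-2\dist(u(y),\,[t_0,t_2])}\,dy.
\end{equation}
\end{theorem}

The idea of deriving uniqueness theorems from a spreading lemma is used in \cite{n1, bns}. From \cite{n1} we also take the Tur\'an lemma on the circle and the averaging over the step of a lattice. The main new points are a coefficient estimate which requires sparseness on only one side of the coefficient (Proposition \ref{key}), and a covering argument in which the scale depends on both the point and the level.
\bigskip

\section{Coefficient estimates}

In this section we prove a discrete inequality for power sums, Proposition \ref{discr}.

Let $m$ be the normalized Lebesgue measure on the unit circle $\TT$. For a Laurent polynomial $F(z)=\sum_kc_kz^k$ we put
$$
T(F)=\int_\TT\log^+|F|\,dm,
$$
and we call $\{k:c_k\ne0\}$ the {\it spectrum} of $F$.

We will use three known facts. The first is Nazarov's form of the Tur\'an lemma on the circle \cite[Chapter 1]{n1}: there is an absolute constant $C_0>0$ such that, for any $F$ with at most $j$ terms and any set $\Gamma\subset\TT$ with $m(\Gamma)\ge1/2$,
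\begin{equation}
\label{naz}
\sum_k|c_k|\le e^{C_0j}\sup_\Gamma|F|.
\end{equation}
The second is Szeg\H{o}'s inequality \cite{gs}: for a positive continuous function $w$ on $\TT$,
\begin{equation}
\label{sz}
\log\det\big(\widehat w(p-q)\big)_{0\le p,q<N}\ge N\int_\TT\log w\,dm.
\end{equation}
The third, needed in later sections, is the Nikolskii inequality of Borwein and Erd\'elyi (\cite{be2}, see also \cite{er}):
\begin{equation}
\label{nik}
|f(y)|^2\le\frac nd\int_{y-d}^{y+d}|f(x)|^2dx,\qquad f\in\En,\quad d>0.
\end{equation}

\subsection{Key proposition}
Two special cases of the next statement are known. If the pole of $F$ at the origin has order $j$, it is the classical bound for the Taylor coefficients in the Nevanlinna class. If $F$ has $j$ terms altogether, it follows from \eqref{naz} (see also \cite{ds}). We need the case where both the order of the pole and the number of positive powers are arbitrary.

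\begin{proposition}
\label{key}
Let $F(z)=\sum_kc_kz^k$ be a Laurent polynomial whose spectrum contains at most $j$ negative integers. Then
$$
\log|c_0|\le C\big(j+T(F)\big).
$$
\end{proposition}

\begin{proof}
We remove the negative powers block by block. Assume that $F$ has a pole of order $D\ge1$ at the origin. Let $\Lambda$ be the part of the spectrum lying in $[-D,-D/4]$ and let $\nu=\#\Lambda\ge1$. In Steps 1--4 we find a number $a>0$ and a Laurent polynomial $F_1$ such that
\begin{enumerate}
\item[(a)] the spectrum of $F_1$ is contained in that of $F$ and in $(-D/2,\infty)$;
\item[(b)] the constant term of $F_1$ is $e^{-C_1a}c_0$, where $C_1$ is an absolute constant;
\item[(c)] $T(F_1)\le T(F)$ and $a\le\nu+2\big(T(F)-T(F_1)\big)$.
\end{enumerate}
\medskip

\noindent{\bf Step 1.}
Let $v\ge0$ be the Poisson integral of $\log^+|F|$. Then $v(0)=T(F)$, and the polynomial $\Phi(z)=z^DF(z)$ satisfies $\log|\Phi|\le v$ in the unit disc. Put $A=8(C_0+5)$. Let $a$ be the least number in $[\nu,\infty)$ for which
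$$
m\big\{\zeta\in\TT:\ v(e^{-2Aa/D}\zeta)\le a\big\}\ge\frac12.
$$
It exists, since all large $a$ have this property by Chebyshev's inequality, and the set of such $a$ is closed by Fatou's lemma. We write
$$
r=e^{-Aa/D},\qquad\Gamma=\{\zeta\in\TT:\ v(r^2\zeta)\le a\}.
$$
Using the minimality of $a$ and passing to the limit from the left, we also get
\begin{equation}
\label{alt}
a=\nu\qquad\text{or}\qquad m\{\zeta\in\TT:\ v(r^2\zeta)\ge a\}\ge\frac12.
\end{equation}
\medskip

\noindent{\bf Step 2.}
Next we create a gap in the spectrum. For $k\in\Lambda$, the function $\rho\mapsto\log(D/|\rho-k|)$ is positive on $[-D/2,-3D/8]$, and its mean over this interval is at most $1+\log16<4$. Hence, the interval contains a point $\rho\notin\Lambda$ with $\sum_{k\in\Lambda}\log(D/|\rho-k|)\le4\nu$. Put
$$
q(t)=\prod_{k\in\Lambda,\ k>\rho}\frac{t-k}D,\qquad G(z)=\sum_kq(k)\,c_k\,(rz)^{k+D}.
$$
By the choice of $\rho$,
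\begin{equation}
\label{qk}
|q(k)|\ge|q(\rho)|\ge e^{-4\nu},\qquad k<\rho.
\end{equation}
Write $G=G_1+G_2$, where $G_1$ consists of the terms with $k<\rho$. Then $G_1$ has at most $\nu$ terms and its degree is at most $5D/8$, while $G_2$ has a zero of order greater than $3D/4$ at the origin.

Fix $\zeta\in\TT$ and let $g(w)=\Phi(r\zeta e^{w/D})$. We have
$$
G(\zeta)=\prod_{k\in\Lambda,\ k>\rho}\bigg(\frac d{dw}-\frac{k+D}D\bigg)g(w)\bigg|_{w=0}.
$$
The function $v(r\zeta e^{w/D})$ is harmonic and nonnegative for $|w|<Aa$. By Harnack's inequality, $\log|g(w)|\le3v(r\zeta)$ for $|w|\le Aa/2$. Since $\nu\le Aa/2$, the Cauchy estimates give $\log|g^{(i)}(0)|\le3v(r\zeta)$ for $0\le i\le\nu$. The numbers $(k+D)/D$, $k\in\Lambda$, lie in $[0,1]$, and so
\begin{equation}
\label{G}
|G(\zeta)|\le2^\nu e^{3v(r\zeta)}\le e^{a+3v(r\zeta)},\qquad\zeta\in\TT.
\end{equation}
\medskip

\noindent{\bf Step 3.}
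Let $\sigma$ be the sum of the moduli of the coefficients of $G_1$. We claim that $\sigma\le e^{Aa}$. By \eqref{G}, $|G_2(\zeta)|\le(1+\sigma)e^{a+3v(r\zeta)}$ on $\TT$. The function $v(rz)$ is harmonic, so this bound and \eqref{G} extend into the disc. Taking into account the zero of $G_2$ at the origin, we obtain
$$
|G(r\zeta)|\le e^{4a},\qquad|G_2(r\zeta)|\le e^{-3Aa/4}(1+\sigma)e^{4a},\qquad\zeta\in\Gamma.
$$
Now apply \eqref{naz} to the polynomial $G_1(r\zeta)$. This gives
$$
e^{-5Aa/8}\sigma\le e^{(C_0+4)a}\big(2+e^{-3Aa/4}\sigma\big).
$$
As $C_0+4=A/8-1$, we have $\sigma\le2e^{(3A/4-1)a}+e^{-a}\sigma$. The claim follows, because $a\ge1$.
\medskip

\noindent{\bf Step 4.}
Let $P(z)=\sum_{k<\rho}c_kz^k$. By Step 3 and \eqref{qk}, for $\zeta\in\TT$,
$$
|P(r^2\zeta)|\le r^{-2D}\sum_{k<\rho}|c_k|r^{k+D}\le e^{(3A+4)a}.
$$
Also, $|F(r^2\zeta)|\le e^{2Aa+v(r^2\zeta)}$. Put $C_1=3A+6$ and
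$$
F_1(z)=e^{-C_1a}\big(F(r^2z)-P(r^2z)\big).
$$
Properties (a) and (b) are clear. We have $\log|F_1(\zeta)|\le v(r^2\zeta)-a$ on $\TT$, whence
$$
T(F_1)\le T(F)-\int_\TT\min\big(v(r^2\zeta),a\big)\,dm(\zeta).
$$
Together with \eqref{alt} this proves (c).
\medskip

\noindent{\bf Step 5.}
Repeat the construction until no negative powers remain. By (a), each repetition divides the order of the pole by more than $2$. Hence, the process stops, and any negative integer belongs to at most two of the sets $\Lambda$. By (c), the sum of all the numbers $a$ does not exceed $2j+2T(F)$. The last function $F_*$ is a polynomial, and so $\log|F_*(0)|\le T(F_*)\le T(F)$. Now (b) gives
$$
\log|c_0|\le 2C_1\big(j+T(F)\big)+T(F).\qedhere
$$
\end{proof}

\subsection{Power sums}
If a power sum is small at both ends of a long segment of integers, then the generating polynomial of this segment has a small characteristic $T$. Combined with Proposition \ref{key}, this gives the following estimate.

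\begin{proposition}
\label{discr}
Let $b_k=\sum_{i=1}^n\gamma_iw_i^k$, $k\in\mathbb{Z}$, where $\gamma_i\in\CC$ and $w_i\in\CC\setminus\{0\}$. Let $N\ge n$ and $0\le p\le H$ be integers, let $J\subset\{0,\dots,p-1\}$, and let $L\ge0$. Assume that
\begin{equation}
\label{small}
\sum_{\substack{-N\le k<p\\ k\notin J}}|b_k|^2+\sum_{H<k\le H+N}|b_k|^2\le1,\qquad\sum_{0\le k\le H}|b_k|^2\le e^{2L}.
\end{equation}
Then, with an absolute constant $C_2\ge1$,
$$
\log|b_p|\le C_2\Big(\frac{nL}N+\#J+1\Big).
$$
\end{proposition}

\begin{proof}
Put $F(z)=\sum_{k=0}^Hb_kz^k$. The matrix $(b_{k-l})$, $0\le k<H+N$, $0\le l<N$, has rank at most $n$. Let $W$ be obtained from it by replacing the entries with $k-l\notin[0,H]$ by zeros. By \eqref{small}, each column changes by a vector of norm at most $1$. Hence, the singular values $s_1\ge\dots\ge s_N$ of $W$ satisfy
$$
\sum_{i>n}s_i^2\le N,\qquad\sum_is_i^2\le Ne^{2L}.
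$$
Note that $W$ is the matrix of multiplication by $F$ on the polynomials of degree less than $N$. Thus, ${\rm Id}+W^*W$ is the Toeplitz matrix with the symbol $1+|F|^2$. By \eqref{sz} and the concavity of the logarithm,
$$
2N\,T(F)\le\sum_i\log(1+s_i^2)\le n\log\Big(1+\frac Nne^{2L}\Big)+N\le2nL+2N.
$$
Let $P(z)=\sum_{0\le k<p,\ k\notin J}b_kz^k$. Since $\log^+(x+y)\le\log^+x+y$ for $x,y\ge0$, and $\int_\TT|P|\,dm\le1$, we get $T(F-P)\le nL/N+2$. It remains to apply Proposition \ref{key} to $z^{-p}(F-P)$.
\end{proof}
\bigskip

\section{Spreading theorem}

In this section we prove Theorem \ref{spread}. For $t\in\RR$ put
$$
w_t(y)=e^{-2|u(y)-t|},
$$
with $w_t=0$ at the zeros of $f$.

\subsection{Estimate at one scale}
First we consider a scale at which $U(x,\cdot)-t$ grows by a large factor, while at the next larger scale its growth is moderate.

\begin{lemma}
\label{cross}
There exist absolute constants $\varepsilon,c>0$ with the following property. Let $f\in\En\setminus\{0\}$, $x,t\in\RR$, $\ell>0$, and let $\Delta=U(x,\ell)-t>0$. Assume that
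\begin{equation}
\label{scale}
U(x,\ell/K)\le t+\Delta/10,\qquad U(x,K\ell)\le t+10\Delta,
\end{equation}
and
\begin{equation}
\label{reg}
\int_{x-K\ell}^{x+K\ell}w_t(y)\,dy\le\frac{\varepsilon\ell}n.
\end{equation}
Then the set
\begin{equation}
\label{S}
S=\{y:\ |y-x|\le\ell,\ \ t<u(y)\le t+\Delta/2\}
\end{equation}
satisfies $|S|\ge c\Delta\ell/n$.
\end{lemma}

\begin{proof}
Fix an integer $B\ge400C_2$ and then choose $\varepsilon>0$ so that
$$
32KB\varepsilon\le1,\qquad\frac1{38}\log\frac1\varepsilon\ge20C_2.
$$
We may assume that $x=t=0$ and $\ell=1$. If $b\ge0$, then $|f|^2\le e^{4b}w_0$ on the set $\{u\le b\}$. Therefore, by \eqref{reg},
\begin{equation}
\label{lev}
\int_{[-K,K]\cap\{u\le b\}}|f|^2\le\frac{\varepsilon e^{4b}}n.
\end{equation}
For $b=10\Delta$ the integral is taken over all of $[-K,K]$, and \eqref{nik} gives $e^{2\Delta}\le\varepsilon e^{40\Delta}$. Thus, $\Delta\ge20C_2$.

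Replacing $f(y)$ by $f(-y)$ if necessary, we may assume that $u$ takes the value $\Delta$ on $(0,1]$. Let $y_0$ be the first point of $(0,1]$ at which $u=\Delta/2$. Put
$$
S_0=\{y\in[0,y_0):\ u(y)>\Delta/10\},\qquad V=\big([-1/K,y_0)\setminus S_0\big)\cup(200,201].
$$
Then $S_0\subset S$. Consider the function
$$
g(y)=e^{-\Delta/4-\Delta y/10}f(y),
$$
which also belongs to $\En$. We have $3\Delta/20\le\log|g(y_0)|\le\Delta/4$. On the first part of $V$ we have $u\le\Delta/10$ and $|g|^2\le e^{-2\Delta/5}|f|^2$. On the second part, $|g|^2\le e^{-40\Delta}|f|^2$. Hence, \eqref{lev} implies that
\begin{equation}
\label{gint}
\int_V|g|^2\le\frac{2\varepsilon}n,\qquad\int_0^{200}|g|^2\le\frac{\varepsilon e^{40\Delta}}n.
\end{equation}

Now we restrict $g$ to a lattice passing through $y_0$. Let $N=Bn$ and $h_0=1/(2KN)$. For any measurable $\varphi\ge0$,
$$
\frac1{h_0}\int_{h_0}^{2h_0}\sum_{k\ne0}\varphi(y_0+kh)\,dh
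=\frac1{h_0}\int_\RR\varphi(y_0+y)\sum_{\frac{|y|}{2h_0}\le k\le\frac{|y|}{h_0}}\frac1k\,dy\le\frac2{h_0}\int_\RR\varphi.
$$
By Chebyshev's inequality, there is $h\in[h_0,2h_0]$ such that
\begin{equation}
\label{lat}
\sum_{k\ne0}\varphi(y_0+kh)\le16KN\int_\RR\varphi
\end{equation}
for each of the three functions $\varphi=|g|^2\one_V$, $\varphi=|g|^2\one_{[0,200]}$ and $\varphi=\one_{S_0}$.

Write the points of $y_0+h\mathbb{Z}$ as $\xi_k=\xi_0+kh$ with $0\le\xi_0<h$. Let $\xi_p=y_0$, and let $\xi_H$ be the last point in $[0,200]$. Put $b_k=g(\xi_k)$ and $J=\{k:\xi_k\in S_0\}$. Since $Nh\le1/K$, all the points involved in the first inequality of \eqref{small} belong to $V$. So this inequality follows from \eqref{gint}, \eqref{lat} and the choice of $\varepsilon$. In the same way,
$$
\sum_{0\le k\le H}|b_k|^2\le\frac12e^{40\Delta}+|g(y_0)|^2\le e^{40\Delta},\qquad\#J\le16KBn|S|.
$$
Proposition \ref{discr} with $L=20\Delta$ gives
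$$
\frac{3\Delta}{20}\le\frac{20C_2\Delta}B+16C_2KBn|S|+C_2.
$$
The first and the last terms on the right are at most $\Delta/20$ each, and the lemma follows.
\end{proof}

\subsection{End of the proof of Theorem \ref{spread}}
The left-hand side of \eqref{spr} is the area of the set $\Omega=X\times(t_0,t_1)$. Denote by $\mathcal{I}$ the integral on the right-hand side, and put $\ell_k=rK^{-k}$. We say that a point $(x,t)\in\Omega$ is {\it regular} if \eqref{reg} holds for all $\ell=\ell_k$, $k\ge0$.

If $(x,t)$ is not regular, then the Hardy--Littlewood maximal function of $w_t\one_I$ exceeds $\varepsilon/(2Kn)$ at $x$. By the weak type estimate, applied for each $t$, the area of the set of such points is at most
\begin{equation}
\label{irr}
Cn\int_{t_0}^{t_1}\int_Iw_t(y)\,dy\,dt\le Cn\,\mathcal{I}.
\end{equation}

Let $(x,t)$ be regular. Put $\Delta_k=U(x,\ell_k)-t$, $k\ge-1$. By the hypothesis,
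$$
\Delta_0>\frac{M-t}{10}>0,\qquad\Delta_{-1}\le M-t<10\Delta_0.
$$
Since $u(x)<t$, the numbers $\Delta_k$ are negative for large $k$. Hence, there is a smallest $k\ge0$ with $\Delta_{k+1}\le\Delta_k/10$. For this $k$ we have $\Delta_k>0$ and $\Delta_{k-1}<10\Delta_k$. Thus, Lemma \ref{cross} applies with $\ell=\ell_k$ and $\Delta=\Delta_k$. In this way we associate with each regular point the numbers $\ell$, $\Delta$ and the set $S$ given by \eqref{S}. As $t+\Delta\le M$, we have
\begin{equation}
\label{Sin}
S\subset\{y\in I:\ t_0<u(y)\le t_2\},\qquad\ell\Delta\le Cn|S|.
\end{equation}

Successively for $k=0,1,2,\dots$ select a maximal family of regular points with $\ell=\ell_k$ whose sets $S$ are pairwise disjoint and do not meet the sets selected before. These sets have positive measure, so only countably many points are selected.

Let $(x',t')$ be any regular point, with the data $\ell'$, $\Delta'$, $S'$. By maximality, there is a selected point $(x,t)$ such that $\ell\ge\ell'$ and $S\cap S'$ contains some point $y$. Then $|x'-x|\le2\ell$ and $t'<u(y)\le t+\Delta/2$. Moreover,
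$$
t'+\Delta'/2\ge u(y)>t,\qquad t'+\Delta'=U(x',\ell')\le U(x,K\ell)\le t+10\Delta.
$$
Subtracting the second inequality from twice the first one, we get $t'>t-10\Delta$. Therefore, all regular points are covered by the rectangles
$$
[x-2\ell,x+2\ell]\times[t-10\Delta,t+\Delta]
$$
corresponding to the selected points. By \eqref{Sin}, their total area is at most
$$
44\sum\ell\Delta\le Cn\sum|S|\le Cn\,\mathcal{I}.
$$
Together with \eqref{irr} this proves the theorem.
\qed
\bigskip

\section{Remez inequality}

In this section we prove Theorem \ref{remez}. We begin with a weaker estimate, which involves an a priori bound for the function.

\begin{lemma}
\label{two}
There exists an absolute constant $\theta\in(0,1)$ with the following property. Let $f\in\En\setminus\{0\}$ satisfy $u\le M$ on $[-1,1]$, where $M\ge0$. Let $E\subset[-1,1]$ be a measurable set such that $\beta=2-|E|\le3/2$ and $\int_E|f|^2\le1/n$. Then
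$$
u(0)\le(1-\theta)M+C(n\beta+1).
$$
\end{lemma}

\begin{proof}
Put $I=[-1,1]$, $I_0=[-7/8,7/8]$ and $r=1/(8K)$. If $t_0\ge0$, then the integrand in \eqref{spr} does not exceed $\min(1,|f|^2)$, and so the integral is at most $\beta+1/n$. Let $Q=C_3(n\beta+1)$, where $C_3$ is a sufficiently large absolute constant. Then we have the following:
\smallskip

{\it if $t_0\ge0$ and $u\le t_0$ on a set $X\subset I_0$ with $|X|\ge r/2$, then there is a point $x\in X$ such that $U(x,r)\le(9t_0+M)/10+Q$.}
\smallskip

\noindent Indeed, put $t_1=t_0+Q$. If $t_1\ge M$, any point of $X$ will do. If $t_1<M$ and there is no such point, then Theorem \ref{spread} gives $Qr/2\le C(n\beta+1)$, which contradicts the choice of $C_3$.

Define $\tau_0=2$ and $\tau_{j+1}=(9\tau_j+M)/10+Q$. We have $|E\cap I_0|\ge1/4$ and $|E\cap\{u>2\}|\le e^{-4}$. So the above statement applies to $X=I_0\cap\{u\le\tau_0\}$ and gives a point $x_1\in I_0$ with $U(x_1,r)\le\tau_1$.

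Suppose that $x_j\in I_0$, $U(x_j,r)\le\tau_j$ and $|x_j|>r$. Take as $X$ the quarter of the interval $[x_j-r,x_j+r]$ which is closest to the origin. We obtain a point $x_{j+1}$ with $|x_{j+1}|\le|x_j|-r/2$ and $U(x_{j+1},r)\le\tau_{j+1}$. For some $j\le16K$ we reach $|x_j|\le r$, and then
$$
u(0)\le\tau_j\le\big(1-(9/10)^j\big)M+2+10Q.
$$
Thus, we may take $\theta=(9/10)^{16K}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{remez}]
We may assume that $\int_E|f|^2=1/(30n)$. The function
$$
\psi=\one_{[-1,1]\setminus E}+3ns|f|^2\one_E
$$
satisfies $\int_\RR\psi\le11s/10$. By F.~Riesz's rising sun lemma, each one-sided maximal function of $\psi$ exceeds $\lambda$ on a set of measure at most $\lambda^{-1}\int_\RR\psi$. For $\lambda=3s/2$ this measure is less than $1$. Hence, there are points $a\in(-1,0)$ and $b\in(0,1)$ such that the mean value of $\psi$ over any interval of the form $[a,a+d]$ or $[b-d,b]$ is at most $3s/2$.

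Put $M=\max_{[a,b]}\log^+|f|$. For $y\in(a,b)$, consider the largest subinterval of $[a,b]$ centered at $y$. It has $a$ or $b$ as an endpoint. After an affine map of this subinterval onto $[-1,1]$, the conditions of Lemma \ref{two} are satisfied with $\beta\le3s$. Therefore,
$$
u(y)\le(1-\theta)M+C(ns+1),\qquad a<y<b.
$$
Taking the supremum over $y$, we get $M\le C(ns+1)/\theta$. In particular, $|f(0)|\le e^{C(ns+1)}$, which is \eqref{rem}.
\end{proof}
\bigskip

\section{Quasianalyticity}

In this section we prove Theorem \ref{quasi} and Corollary \ref{rearr}.

\subsection{Proof of sufficiency in Theorem \ref{quasi}}
Assume that \eqref{div} holds and that $f\in\mathcal{Q}(\delta)$ vanishes on a set $Z$ of positive measure. Multiplying $f$ and $\delta$ by constants, we may assume that $\|f\|_{L^2(I)}\le1$ and $d_n(f)\le\delta_n\le1$. For $i\ge0$, let $n_i$ be the smallest $n$ with $\delta_n<\exp(-2^i)$. Then
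$$
\sum_n\frac1{n^2}\log\frac1{\delta_n}\le\sum_n\frac1{n^2}\Big(1+\sum_{i:\,n_i\le n}2^i\Big)\le2+2\sum_i\frac{2^i}{n_i}.
$$
The indices with $n_i>4^i$ make a finite contribution to the last sum. Thus,
\begin{equation}
\label{div2}
\sum_{i\in\mathcal{N}}\frac{2^i}{n_i}=\infty,\qquad\mathcal{N}=\{i:\ n_i\le4^i\}.
\end{equation}

Let $Z^*$ be the set of the interior points of $I$ all of whose neighborhoods meet $Z$ in a set of positive measure. It is nonempty and relatively closed in the interior of $I$. We will show that $f=0$ a.e.\ near each point of $Z^*$. Then $Z^*$ is also open, and so $f=0$ a.e.\ on $I$.

Let $z\in Z^*$. Choose $r>0$ so that $I'=[z-2Kr,z+2Kr]$ lies in the interior of $I$, and put $I''=[z-r/2,z+r/2]$. Assume, to the contrary, that $\|f\|_{L^2(I'')}>0$.

Take a large $i\in\mathcal{N}$ and write $P=2^i$, $n=n_i$. Choose $g\in\En$ with $\|f-g\|_{L^2(I)}<e^{-P}$. Since $n\le P^2$, inequality \eqref{nik} shows that $|g|\le e^{P/20}$ on $I'$. The set
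$$
X=\{x\in Z\cap I'':\ |g(x)|\le e^{-P/2}\}
$$
satisfies $|X|\ge|Z\cap I''|-e^{-P}\ge|Z\cap I''|/2$. For $x\in X$ we have $I''\subset[x-r,x+r]$, and $\max_{I''}|g|$ is bounded from below by a positive number independent of $i$. So we may apply Theorem \ref{spread} to $g$ on $I'$ with
$$
t_0=-P/2,\qquad t_1=-P/4,\qquad M=P/20,\qquad t_2=-P/10.
$$

Let us estimate the integral in \eqref{spr}. The integrand is at most $1$, and it is at most $e^{-P/20}$ outside the set
$$
Y=\{y\in I':\ e^{-3P/5}\le|g(y)|\le e^{-3P/40}\}.
$$
We have $|f-g|\le e^{-3P/4}$ outside a set of measure at most $e^{-P/2}$. Hence, up to a set of this measure, $Y$ is contained in
$$
Y_i=\{y\in I:\ e^{-P}<|f(y)|\le e^{-P/16}\}.
$$
We conclude that, for all sufficiently large $i\in\mathcal{N}$,
$$
\frac{2^i}{n_i}\,|Z\cap I''|\le C|Y_i|+C(1+|I|)\exp(-2^i/20).
$$
Each point belongs to at most four of the sets $Y_i$. So the right-hand side is summable in $i$, which contradicts \eqref{div2}.
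\qed

\begin{proof}[Proof of Corollary \ref{rearr}]
If only finitely many $a_k$ are nonzero, then $f$ is entire and there is nothing to prove. Otherwise, in case (i) we apply Theorem \ref{quasi} on all large intervals with $\delta_n=\sum_{k>n}|a_k|$. In case (ii) we take $I=[-\pi,\pi]$ and $\delta_n=(a_n^*)^{1/2}$, and note that
$$
d_n(f)^2\le2\pi\sum_{k>n}(a_k^*)^2\le2\pi a_n^*\sum_k|a_k|.\qedhere
$$
\end{proof}

\subsection{Proof of necessity in Theorem \ref{quasi}}
This part is classical. We may assume that $I=[-\pi,\pi]$. By the Paley--Wiener construction (see \cite[Chapter IV]{ko}), if $\omega$ is a nondecreasing function on $[0,\infty)$ with $\int_1^\infty t^{-2}\omega(t)\,dt<\infty$, then any interval supports a nonzero continuous function $f$ with $|\widehat f(t)|\le e^{-\omega(|t|)}$. Hence, if the series in \eqref{div} converges, there is a nonzero continuous $f$ supported by $[0,1]$ whose Fourier coefficients satisfy
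$$
|a_k|\le\frac{\delta_{2|k|+1}}{(2|k|+1)^2},\qquad k\in\mathbb{Z}.
$$
Arrange the frequencies in the order $0,1,-1,2,-2,\dots$. Then the modulus of the $j$-th coefficient is at most $\delta_j/j^2$. Thus, $f\in\mathcal{Q}(\delta)$, and $f$ vanishes on $[-\pi,0]$.
\qed
\medskip

The same function shows that the divergence conditions in Corollary \ref{rearr} cannot be weakened.
\bigskip

\section{Examples}
\label{exx}

The following examples show that Theorem \ref{remez} is sharp up to the value of the constant $C$.

\begin{example}
\label{e1}
{\rm For $f(x)=\sum_{k=1}^ne^{i\pi kx}$ we have $|f(0)|^2=n^2$ and $\int_{-1}^1|f|^2=2n$. So the factor $n$ in \eqref{rem} is needed even for $E=[-1,1]$. The exponential factor is needed already for real exponents: by \cite[Theorem 1]{be1},
$$
R_n(s)\ge e^{c(n-1)s},\qquad0<s\le1/2.
$$}
\end{example}

\begin{example}
\label{e2}
{\rm The bound $R_n(s)\le e^{Cns}$, which holds for real exponents, fails for complex ones when $s$ is small. Let $f(x)=\sum_{k=1}^ne^{i\pi2^kx}$. By the classical inequality for lacunary series \cite[Chapter V, \S8]{zy}, $\|f\|_{L^q(-1,1)}\le C\sqrt{qn}$ for $q\ge2$. Taking $q=2\log(2/s)$, we see that $|f|\le C\sqrt{n\log(2/s)}$ on $[-1,1]$ outside a set of measure at most $s$. Since $f(0)=n$,
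$$
R_n(s)\ge c\bigg(\frac n{\log(2/s)}\bigg)^{1/2}.
$$}
\end{example}

\begin{proof}[Proof of Corollary \ref{order}]
Theorem \ref{remez} gives $R_n(s)\le C\sqrt n\,e^{Cns}$. For $s\ge e^{-\sqrt n}$, Examples \ref{e1} and \ref{e2} give $R_n(s)\ge\max\big(e^{c(n-1)s},\,cn^{1/4}\big)$.
\end{proof}

\end{document}
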